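\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}

\title{Uniqueness of cylindrical tangent cones without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove uniqueness of multiplicity one tangent cones $C\times\R^k$ for area-minimizing currents of any codimension, with no assumption on the degree one Jacobi fields of $C$. The cone $C$ is smooth away from its vertex and strictly minimizing in a quantitative sense. Uniqueness holds if $C$ is non-resonant. It also holds, with no further condition on the Jacobi fields, if points of full density span the axis along a single sequence of blowups. Simon's theorems on cylindrical cones \cite{Simon93,Simon94} require $C$ to be integrable. To avoid this we compare the current with its own translates rather than with a cone.
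\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $T$ be an area-minimizing integral current in Euclidean space, with $0$ in its support. The blowups $\rho^{-1}T$ converge along subsequences to minimizing cones as $\rho\to0$, and it is not known in general whether the limit can depend on the subsequence. When one tangent cone has multiplicity one and an isolated singularity, Allard--Almgren~\cite{AA81} proved uniqueness provided that the cone is integrable, meaning that its degree one Jacobi fields come from families of minimal cones. Simon~\cite{Simon83} removed this hypothesis by means of a \L{}ojasiewicz inequality. Our aim is to take the same step for cylinders $C\times\R^k$, where $C$ is smooth away from its vertex.

For such cylinders Simon proved two uniqueness theorems that apply at a given point. In \cite{Simon93} the codimension is arbitrary, $C$ is integrable, and the set of points of full density is assumed to have no gaps along the axis, at every scale. In \cite{Simon94} gaps are allowed, but $C$ is a strictly stable and strictly minimizing hypercone whose Jacobi fields of integer degree at most one come from rigid motions. This last condition fails for the cones over $S^3\times S^3$ and $S^2\times S^4$. They were treated by Sz\'ekelyhidi~\cite{Sz} and Firester--Tsiamis--Wang~\cite{FTW} for $k=1$, and by Huang--Zhao~\cite{HZ} for all $k$; see also \cite{C33}, and Collins--Li~\cite{CL} for special Lagrangians. The cross section $C$ is integrable in all of these works. For general $C$, the results of Simon~\cite{Simon95} give uniqueness only at $\mathcal H^k$-almost every point.

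Let $C\subset\R^N$ be the $m$-dimensional cone over a closed, connected, oriented, embedded minimal submanifold $\Gamma\subset S^{N-1}$, not a great sphere. We assume the following.

\bigskip
\noindent{\bf Condition (\dag).} One of these holds.
\begin{itemize}
\item[(\dag1)] There is $c>0$ such that for every $R$, and every integral $m$-cycle $S$ which equals $C$ outside a compact subset of $B_R$,
\[ \|S\|(B_R)-\|C\|(B_R)\geq c\int\frac{\dist(x,C)^2}{|x|^2}\,d\|S\|. \]
\item[(\dag2)] $N=m+1$, and $C$ is strictly stable and strictly minimizing in the sense of Hardt--Simon~\cite{HS}.
\end{itemize}

\bigskip
Many cones satisfy (\dag1). For instance the minimal product of any closed, connected, oriented, embedded minimal submanifold of a sphere with a sphere of large dimension spans such a cone; see Section~\ref{sec:app}.

Let $\lambda_1\leq\lambda_2\leq\ldots$ be the eigenvalues of $-\Delta^\perp-\tilde A$ on normal fields of $\Gamma$, where $\tilde A$ is the Simons operator, and let $\phi_j$ be the eigenfields. Condition (\dag) implies strict stability, $\lambda_1>-(m-2)^2/4$. The cone has the Jacobi fields $|x|^{\gamma_j}\phi_j$, where
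\[ \gamma_j=-\frac{m-2}{2}+\sqrt{\frac{(m-2)^2}{4}+\lambda_j}. \]
We call $C$ \emph{non-resonant} if no $\gamma_j$ is a negative integer, and the fields with $\gamma_j=0$ all come from translations. Nothing is assumed about degree one. Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that $C$ satisfies (\dag) and $k\geq1$. Let $T$ be area-minimizing near $0\in\R^N\times\R^k$, and suppose that $\rho_i^{-1}T\to C\times\R^k$ with multiplicity one for some $\rho_i\to0$. Assume one of the following.
\begin{itemize}
\item[(a)] $C$ is non-resonant.
\item[(b)] There are points $q_i^1,\ldots,q_i^k$ whose densities satisfy $\liminf_i\Theta_T(q_i^a)\geq\Theta_T(0)$, and such that the $\rho_i^{-1}q_i^a$ converge to a basis of $\{0\}\times\R^k$.
\end{itemize}
Then $C\times\R^k$ is the unique tangent cone of $T$ at $0$. Moreover there are $K,\mu>0$ such that for small $z\in\operatorname{spt}T$ and $v\in\{0\}\times\R^k$,
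\begin{equation}\label{eq:rates}
\dist(z,C\times\R^k)\leq K|z|\,\big|\ln|z|\big|^{-\mu},\qquad \dist(z+v,\operatorname{spt}T)\leq K(|z|+|v|)^{1+\mu}.
\end{equation}
\end{thm}

Thus $T$ becomes invariant along the axis at a power rate, even if it approaches its tangent cone only logarithmically. Part (a) extends \cite{Simon94} to non-integrable cones and to all codimensions. Part (b) shows that under (\dag) the integrability in \cite{Simon93} is not needed for uniqueness, and that the absence of gaps can be weakened to a condition on $k$ points along one sequence of scales. The same proof works at infinity.

\begin{thm}\label{thm:infty}
Suppose that $C$ satisfies (\dag) and is non-resonant. If an entire area-minimizing current has $C\times\R^k$ as a multiplicity one tangent cone at infinity, then it has no other tangent cone at infinity.
\end{thm}

Since (b) involves only one sequence of scales, it can be combined with dimension reduction.

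\begin{cor}\label{cor:dim}
Let $T$ be area-minimizing. Let $Z$ be the set of interior points at which each tangent cone with a $k$-dimensional group of translation symmetries is a rotation of a multiplicity one cylinder $C\times\R^k$, for some $C$ satisfying (\dag). The set of points of $Z$ with more than one tangent cone has Hausdorff dimension at most $k-1$, and it is countable if $k=1$.
\end{cor}

These results fall short of uniqueness for all cylinders. They do not apply to a resonant cone at a point where (b) fails, and so they do not contain the theorems of \cite{Sz,FTW,HZ} on the two resonant quadratic cones. Those proofs use the sign of an explicit obstruction, for which we have no substitute in general.

The usual way to prove such theorems is to estimate the distance from $T$ to a family of model surfaces. This needs a non-concentration estimate near the axis, which in \cite{Sz} comes from barriers built out of the Hardt--Simon foliation. When $C$ is not integrable, the distance to any cylindrical cone can be dominated by a slowly varying perturbation of the cross section, and in higher codimension there is no foliation.

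We instead define a weighted distance $D$ between $T$ and its translates along the axis. It does not see perturbations of the cross section. In Proposition~\ref{prop:nonconc} we show that $D$ cannot concentrate near the axis, by blowing up at a point where a stronger weighted norm is almost attained. The limit is ruled out by a Liouville theorem, which is where we use strict minimality. This leads to a three annulus lemma for $D$.

If $D$ decays geometrically across a range of scales, then the slice of $T$ through the origin is minimal up to a summable error. We can then apply the \L{}ojasiewicz inequality on the smooth link $\Gamma$. Otherwise the tilt of $T$ is modeled on a degree zero Jacobi field that is not a translation, and each of (a) and (b) excludes this.

Several ingredients are borrowed. The scheme of a sup norm non-concentration estimate followed by a three annulus lemma follows \cite{Sz}, which builds on \cite{Simon83,CT}. Deriving an estimate from a Liouville theorem by scaling is a standard device, as in \cite{Simon97}. The first variation identity in Section~\ref{sec:liouville} is from \cite{Simon93}, and the \L{}ojasiewicz inequality was applied to slices in \cite{Simon95}. For Liouville theorems near cylinders in codimension one see \cite{Simon21,ES}, and for a quantitative treatment of strict minimality of hypercones see Niu~\cite{Niu}.

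Section~\ref{sec:jacobi} contains the linear theory, and Section~\ref{sec:liouville} the Liouville theorem. In Section~\ref{sec:nonconc} we define $D$ and prove the non-concentration and three annulus results. Theorems~\ref{thm:main} and \ref{thm:infty} are proved in Section~\ref{sec:main}. In Section~\ref{sec:app} we prove Corollary~\ref{cor:dim} and give examples.

\subsection{Notation and conventions}
Our currents have no boundary in the region considered, and in set notation we identify them with their supports. Area-minimizing currents with local mass bounds have convergent subsequences. Their mass measures then converge weakly, and their supports converge locally in the Hausdorff sense. By Allard's theorem the convergence is smooth near multiplicity one regular points of the limit. See \cite{SimonGMT} for these facts, and for the monotonicity formula and the constancy theorem.

\begin{itemize}
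\item We write $z=(x,y)\in\R^N\times\R^k$, $r=|x|$ and $n=m+k$. The axis $\{0\}\times\R^k$ is also denoted by $\R^k$. The ball $B_\rho$ is open and centered at $0$.
\item $\CC=C\times\R^k$, and $\Theta$ is its density at $0$. The density ratio of $T$ in $B_\rho(z)$ is $\Theta_T(z,\rho)$.
\item $b^\perp$ is the normal part of a vector $b$. Since $C$ is regular and not flat, $b^\perp\not\equiv0$ on $C$ for each non-zero $b\in\R^N$. In particular $\lambda_1\leq0$ and $m\geq3$.
\item $\mathbf d$ is a metric inducing weak convergence of mass measures. A current defined in a ball is extended by zero for this purpose.
\item We fix $\kappa\in(0,1/3)$ with $3\kappa<\gamma_1+\frac{m-2}{2}$, and set
\[ \delta'=\tfrac{m-2}{2}+\kappa,\qquad \delta=\tfrac{m-2}{2}+2\kappa. \]
Note that $-\gamma_1<\delta'<\delta<m/2$, so $r^{-\delta}$ is locally in $L^2$ on $\CC$.
\item $K$ and $c$ are positive constants that may change from line to line.
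\end{itemize}

\section{Jacobi fields on $C\times\R^k$}\label{sec:jacobi}
Jacobi fields on $\CC$ are normal fields, defined away from the axis. The following expansion is due to Simon~\cite[Appendix 1]{Simon94} in codimension one. We include the argument in general.

\begin{lemma}\label{lem:expand}
Let $u$ be a Jacobi field on $\CC\cap B_1$ with $u/r\in L^2_{loc}(B_1)$. Then $u=\sum u_p$, where $u_p$ is a homogeneous Jacobi field of degree $p$, and the $u_p$ are orthogonal in $L^2(\CC\cap B_\rho)$ for each $\rho$. Each non-zero $u_p$ is a polynomial in $y$. If its degree in $y$ is $l$, then $p=\gamma_j+l$ for some $j$, and its top coefficients are Jacobi fields on $C$ of degree $\gamma_j$. In particular
\begin{equation}\label{eq:expand}
\rho^{-n}\int_{\CC\cap B_\rho}|u|^2=\sum_{p\geq\gamma_1}c_p^2\rho^{2p}.
\end{equation}
\end{lemma}
\begin{proof}
By interior estimates, the energy $\int|\nabla u|^2+r^{-2}|u|^2$ is locally finite. Cutting off in $r$, we see that $u$ is a weak solution against all compactly supported fields of finite energy. By strict stability the second variation of $\CC$ is comparable to this energy. The Jacobi operator of the link of $\CC$, on fields of finite energy, therefore has discrete spectrum.

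Expand $u$ in its eigenfields. Each coefficient is a combination of two powers of $|z|$, and finiteness of the energy excludes the smaller one. This gives the $u_p$.

The Caccioppoli inequality for difference quotients shows that all $y$-derivatives of $u_p$ have locally finite energy. They are homogeneous, so those of high order vanish. The last non-zero ones are homogeneous Jacobi fields on $C$ with locally finite energy, and so their degree is one of the $\gamma_j$.
\end{proof}

\begin{lemma}\label{lem:sup}
Let $u$ be a Jacobi field on $\CC\cap B_1$ with $r^\delta u$ bounded. Then $u/r\in L^2_{loc}(B_1)$, and
\[ \sup_{B_{1/2}}r^\delta\big(|u|+|\nabla_yu|\big)\leq K\|u\|_{L^2(B_1)}. \]
A Jacobi field on all of $\CC$ with $|u|\leq Kr^{-\delta'}$ is zero.
\end{lemma}
\begin{proof}
Let $\omega(r,y)$ be the norm of $u(r\,\cdot,y)$ in $L^2(\Gamma)$. It is a weak subsolution of
\[ \mathcal L=\partial_r^2+\frac{m-1}{r}\partial_r-\frac{\lambda_1}{r^2}+\Delta_y. \]
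For $|\beta-\frac{m-2}{2}|\leq3\kappa$ we have $\mathcal Lr^{-\beta}\leq-cr^{-\beta-2}$. Fix $\beta=\delta-3\kappa$, and suppose that $\omega\leq r^{-\delta}$. For $|y_0|<2/3$, a large fixed $K$ and any $\epsilon>0$, the function
\[ Kr^{-\beta}+64|y-y_0|^2r^{-\delta}+\epsilon r^{-\delta-\kappa} \]
is a positive supersolution on $\{r<1/8,\ |y-y_0|<1/8\}$. It dominates $\omega$ on the boundary and as $r\to0$. Letting $\epsilon\to0$ gives $\omega(r,y_0)\leq Kr^{-\beta}$, and interior estimates then give
\begin{equation}\label{eq:improve}
\sup_{B_{1/2}}r^\beta|u|\leq K\sup_{B_1}r^\delta|u|.
\end{equation}
This can be applied in any ball centered on the axis. As $\beta<\frac{m-2}2$, we get $u/r\in L^2_{loc}$.

Let $M(\tau)=\sup_{B_\tau}r^\delta|u|$. Use \eqref{eq:improve} in balls of radius comparable to $s$ where $r/s$ is small, and interior estimates elsewhere. This gives
\[ M(\tau)\leq\tfrac12M(\tau+s)+Ks^{-n/2}\|u\|_{L^2(B_1)}. \]
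By the usual iteration, $M(\tau)\leq K_\tau\|u\|_{L^2(B_1)}$ for $\tau<1$. Then \eqref{eq:improve} and interior estimates bound $\nabla u$ in $L^2(B_{3/4})$ by $K\|u\|_{L^2(B_1)}$. Applying the estimate for $M$ to difference quotients in $y$ gives the bound for $\nabla_yu$.

For the last claim, the left side of \eqref{eq:expand} is $O(\rho^{-2\delta'})$ as $\rho\to\infty$, while $\gamma_1>-\delta'$.
\end{proof}

\section{A Liouville theorem}\label{sec:liouville}
We now prove the nonlinear version of the last statement in Lemma~\ref{lem:sup}.

\begin{prop}\label{prop:liouville}
Let $T\neq0$ be an entire area-minimizing current with all density ratios at most $\Theta$. If $\dist(z,\CC)\leq Kr^{-\delta'}$ on $T$, then $T=\pm\CC$.
\end{prop}

By the constancy theorem it is enough to show that $T$ is supported in $\CC$. Under (\dag1) we use the following estimate, in which $\varrho=\dist(\cdot,\CC)$.

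\begin{lemma}\label{lem:hardy}
Assume (\dag1). If $S$ is area-minimizing in $B_4$ and its mass measure is sufficiently close there to that of $\CC$, then
\[ \int_{B_{1/2}}\frac{\varrho^2}{r^2}\,d\|S\|\leq KE,\qquad\text{where }E=\int_{B_3}\varrho^2\,d\|S\|. \]
\end{lemma}
\begin{proof}
Write $x^\perp$ for the part of $(x,0)$ normal to $S$. We first note that
\begin{equation}\label{eq:tilt}
\int_{B_2}|x^\perp|^2\,d\|S\|\leq KE.
\end{equation}
Where $\varrho\geq cr$ this holds pointwise. Elsewhere $|x^\perp|\leq\varrho+r\vartheta$, where $\vartheta$ is the distance between the tangent plane of $S$ and that of $\CC$ at the nearest point. Since $\CC$ is minimal, we have $\operatorname{div}_SD\varrho^2\geq c\vartheta^2-K\varrho^2/r^2$ there. This gives the usual tilt-excess inequality $\int_B\vartheta^2\leq Kr^{-2}\int_{2B}\varrho^2$ in balls $B$ whose radius is a small multiple of $r$. Summing over a Whitney cover gives \eqref{eq:tilt}.

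Let $\eta(y)$ and $\chi(r)$ be cutoff functions, equal to $1$ on $|y|\leq1/2$ and $r\leq1/2$, and vanishing for $|y|\geq1$ and $r\geq1$. Set $w=m\chi+r\chi'$ and $\tau=\sum_a|\partial_{y_a}^\perp|^2$. The first variation along $\eta^2\chi\cdot(x,0)$ gives
\[ \int\eta^2w+\eta^2\chi\tau\,d\|S\|=\int\eta^2\frac{\chi'}{r}|x^\perp|^2+2\eta\chi\,x^\perp\cdot D\eta\,d\|S\|. \]
We have $|x^\perp\cdot D\eta|\leq|x^\perp||D\eta|\tau^{1/2}$, so \eqref{eq:tilt} implies $\int\eta^2w\,d\|S\|\leq KE$. The same identity shows that $\int\eta^2w\,d\|\CC\|=0$.

On $\{1/8<r<5/4,\ |y|<5/4\}$ the current $S$ is the graph of a small normal field $u$ over $\CC$, with $\int|u|^2+|\nabla u|^2\leq KE$. Cut off $u$ to get a cycle $S'$ that equals $S$ for $r\leq1/4$ and $\pm\CC$ for $r\geq2/5$. Both the area element of a normal graph and the value of $r$ on it differ from those of $\CC$ only at second order. Since $w=m$ for $r\leq1/2$, it follows that
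\[ \int\eta^2\,(d\|S'\|-d\|\CC\|)\leq KE. \]
Let $J\leq1$ be the Jacobian of $y$ on $S'$. Apply the coarea formula, and (\dag1) to almost every slice of $S'$. The left side is then at least
\[ \int\eta^2\Big(1-J+cJ\frac{\varrho^2}{r^2}\Big)\,d\|S'\|. \]
As $\varrho\leq r$, this bounds the required integral on $\{r\leq1/4\}$. On the rest of $B_{1/2}$ the estimate is immediate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:liouville}]
Assume (\dag1). The blowdowns of $T$ are non-zero and supported in $\CC$, so they equal $\pm\CC$. Let $E(R)=R^{-n}\int_{B_R}\varrho^2\,d\|T\|$. The mass of $T$ in $B_R\cap\{r<s\}$ is at most $Ks^mR^k$ for $s\leq R$, and so $E(R)\leq KR^{-2\delta'}$ for $R\geq1$.

Suppose that $E\not\equiv0$. Since $2\delta'>m-2$, there are $R_i\to\infty$ with
\[ 0<E(8R_i)\leq8^{2-m}E(R_i). \]
Divide the graph functions of $R_i^{-1}T$ by $R_i^{-1}E(R_i)^{1/2}$. A subsequence converges away from the axis to a Jacobi field $u$ on $\CC\cap B_8$. Lemma~\ref{lem:hardy}, applied in balls centered on the axis, shows that $u/r\in L^2_{loc}(B_8)$. It also shows that no $L^2$ mass is lost at the axis in $B_1$. Hence
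\[ \int_{B_1}|u|^2=1,\qquad 8^{-n}\int_{B_8}|u|^2\leq8^{2-m}. \]
This contradicts \eqref{eq:expand}, because $2\gamma_1>2-m$.

Now assume (\dag2). By \cite{HS}, each side of $C$ is foliated by the dilations of a smooth minimal hypersurface $H$, whose distance from $C$ is comparable to $r^{\gamma_1}$ at infinity. Let $\lambda$ be the function on that side which equals $t$ on $tH\times\R^k$. On $T$ it is bounded, and it tends to $0$ as $r\to\infty$.

Suppose that its supremum $t$ on $T$ is positive. Then it is attained on a limit of translates of $T$ along the axis. By the maximum principle of Solomon--White~\cite{SW}, this limit contains $tH\times\R^k$. That contradicts the bound $\varrho\leq Kr^{-\delta'}$.
\end{proof}

\section{Non-concentration}\label{sec:nonconc}
For part (b) of Theorem~\ref{thm:main} we will compare a current near two different points, so we work with pairs $P=(T,T')$ of currents containing the origin. A single current $T$ stands for the pair $(T,T)$.

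\begin{definition}
Let $V$ be a $k$-dimensional subspace and $r_V=\dist(\cdot,V)$. For $\beta>0$ let
\[ W_V^\beta(P;\rho)=\sup\ t\,(r_V(z)+t)^\beta,\qquad t=\dist(z+v,S'). \]
The supremum is over $S,S'\in\{T,T'\}$, $z\in S\cap B_\rho$, and $v\in V$ with $z+v\in B_\rho$. We set
\[ D_V(P;\rho)=\rho^{-1-\delta}W_V^\delta(P;\rho),\qquad D(P;\rho)=\inf_VD_V(P;\rho). \]
\end{definition}

The quantity $D$ is scale invariant and at most $2^\delta$, and $W$ is nondecreasing in $\rho$. For bounded $r,t,\theta\geq0$ we have
\[ (t+\theta)(r+t+2\theta)^\delta\leq K\big(t(r+t)^\delta+\theta\big), \]
as one sees from the cases $t\geq\theta$ and $t\leq\theta$. It follows that
\begin{align}
D_{V'}(P;\rho/2)&\leq K\big(D_V(P;\rho)+|V-V'|\big),\label{eq:axis}\\
D_V((T,T-q);\rho)&\leq K\big(D_V(T;3\rho)+r_V(q)/\rho\big)\quad\text{for }q\in T\cap B_\rho.\label{eq:shift}
\end{align}

\begin{definition}
Let $\epsilon>0$ and $\sigma\in[0,1]$. The pair $P$ is \emph{$(\epsilon,\sigma)$-admissible} if
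\begin{itemize}
\item both currents are area-minimizing in $B_{1/\epsilon}$, with density ratio at most $\Theta+\epsilon$ in that ball;
\item $\mathbf d(s^{-1}T,\CC)\leq\epsilon$ for all positive $s\in[\sigma,1]$.
\end{itemize}
\end{definition}

By monotonicity, $s^{-1}P$ is then $(\epsilon,\sigma/s)$-admissible for $s\in[\sigma,1]$. As $\epsilon\to0$, all limits of these currents, and of their blowups at bounded points, have density ratios at most $\Theta$.

The next result improves the weight from $\delta$ to $\delta'$ on a smaller ball. Note that $d$ may be much smaller than the distance from $T$ to any cone.

\begin{prop}\label{prop:nonconc}
There are $K,\epsilon_*>0$ with the following property. Suppose that $P$ is $(\epsilon_*,\sigma)$-admissible, $0<d\leq\epsilon_*$, $\sigma\leq d$ and $D_V(P;1)\leq d$. Then $W_V^{\delta'}(P;1/2)\leq Kd$.
\end{prop}
\begin{proof}
Write $W(\tau)=W_V^{\delta'}(P;\tau)$. Suppose there is a sequence of such pairs with $\epsilon_*\to0$ and $W(1/2)/d\to\infty$. We omit its index. Since $T\to\CC$ and $d\to0$, we have $V\to\R^k$. After rotations tending to the identity we can assume that $V=\R^k$.

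\bigskip
\noindent{\em Step 1.} We choose the point at which to blow up. Let $\ell(\tau)=(d/W(\tau))^{1/(2\kappa)}$. Start at $\tau=1/2$, and replace $\tau$ by $\tau+\ell(\tau)$ as long as this more than doubles $W$. The steps decrease geometrically and their sum tends to $0$. Since $W$ is bounded, we reach $\tau$ with $\tau+\ell<1$ and
\[ W(\tau+\ell)\leq2W(\tau),\qquad\ell=\ell(\tau)\to0. \]

Choose $S,S'$ and points $z=(x,y_1)\in S$, $z+v=(x,y_2)$ in $B_\tau$ with
\[ ts^{\delta'}\geq\tfrac12W(\tau),\qquad\text{where }t=\dist(z+v,S'),\quad s=|x|+t. \]
Since $ts^\delta\leq d$, we have $s^\kappa\leq2d/W(\tau)$, so $s\leq K\ell^2$. Also $s\geq s^{1+\delta'}\geq W(\tau)/2\geq\sigma$.

\bigskip
\noindent{\em Step 2.} Consider the three blowups
\[ S^0=s^{-1}T,\qquad S^1=s^{-1}(S-(0,y_1)),\qquad S^2=s^{-1}(S'-(0,y_2)), \]
and let $\lambda=t/s\leq1$. Their centers differ by vectors in $V$. The bound on $W(\tau+\ell)$ therefore gives, for $a,b\in\{0,1,2\}$,
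\begin{equation}\label{eq:three}
\dist(\zeta,S^b)\leq4\lambda\,r(\zeta)^{-\delta'}\quad\text{for }\zeta\in S^a\cap B_{\ell/s}.
\end{equation}
Here $\ell/s\to\infty$. By admissibility $S^0\to\CC$ as measures. By \eqref{eq:three}, any limits of $S^1$ and $S^2$ are non-zero and satisfy the hypotheses of Proposition~\ref{prop:liouville}. So they equal $\pm\CC$.

The point $\zeta=(x/s,0)\in S^1$ has distance $\lambda$ from $S^2$. It follows that $\lambda\to0$, and $r(\zeta)=1-\lambda\to1$. Away from the axis, $S^1$ and $S^2$ are the graphs of fields $u^1,u^2\to0$ over $\CC$. By \eqref{eq:three} and elliptic estimates, a subsequence of $(u^1-u^2)/\lambda$ converges to a Jacobi field $u$ on $\CC$ with $|u|\leq4r^{-\delta'}$. At the limit of $\zeta$ we have $|u|=1$. This contradicts Lemma~\ref{lem:sup}.
\end{proof}

The linearization of a pair is a tuple of Jacobi fields $U=(\psi_1,\ldots,\psi_k,h)$. The $\psi_a$ measure the tilt of $T$ along the axis, and $h$ measures the displacement of $T'$ from $T$. We use the norm
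\[ \|U\|_\rho^2=\rho^{-n}\int_{\CC\cap B_\rho}|\psi|^2+\rho^{-2}|h|^2. \]
For a plane $V$ near $\R^k$, let $e_a(V)\in V$ be the vector that projects to the $a$-th basis vector $e_a$ of $\R^k$.

\begin{lemma}\label{lem:lin}
Fix $\rho,A>0$. Let $P_i=(T_i,T_i')$ be area-minimizing pairs whose mass measures converge to that of $\CC$ in $B_\rho$. Let $u_i,u_i'$ be their graph functions away from the axis. Suppose that $D_{V_i}(P_i;\rho)\leq Ad_i$, where $0<d_i\to0$. Then $V_i\to\R^k$, and the following hold along a subsequence, with $K$ independent of $A$ and $\rho$.
\begin{itemize}
\item[(i)] The fields $e_a(V_i)^\perp/d_i$ on $T_i$, and $(u_i'-u_i)/d_i$, converge to Jacobi fields $\psi_a,h$ on $\CC\cap B_{\rho/4}$. These are $O(r^{-\delta})$, and $\|U\|_{\rho/4}\leq KA$.
\item[(ii)] If $\rho^{-1}P_i$ is $(\epsilon_*,\sigma_i)$-admissible with $\sigma_i=O(d_i)$, then
\[ \limsup d_i^{-1}D_{V_i}(P_i;\rho/16)\leq K\|U\|_{\rho/4}. \]
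\item[(iii)] If also $D_{V_i'}(P_i;\rho')=O(d_i)$ for some fixed $\rho'$, then $|V_i-V_i'|=O(d_i)$. If $e_a(V_i')=e_a(V_i)+d_i(b_a+o(1))$ with $b_a\in\R^N$, then replacing $V_i$ by $V_i'$ adds $b_a^\perp$ to $\psi_a$ and leaves $h$ unchanged.
\end{itemize}
\end{lemma}
\begin{proof}
Scale so that $\rho=1$. As before $V_i\to\R^k$, and we rotate so that $V_i=\R^k$. Then $e_a^\perp$ equals $-\partial_{y_a}u_i$ up to a relative error tending to $0$.

(i) For $v\in\R^k$ with $|v|\leq1/2$, let $g_v=u_i(\cdot+v)-u_i$ on $B_{1/2}$. On compact sets away from the axis, $g_v$ and $u_i'-u_i$ are bounded by $(A+o(1))d_ir^{-\delta}$. They solve linear elliptic systems that converge to the Jacobi equation, as does $\partial_{y_a}u_i$. We have the identity
\begin{equation}\label{eq:average}
\partial_{y_a}u_i=2g_{e_a/2}-2\int_0^{1/2}\partial_{y_a}g_{te_a}\,dt.
\end{equation}
So $\partial_{y_a}u_i$ is $O(d_i)$ on such sets, along with its derivatives, and we can pass to limits. Apply Lemma~\ref{lem:sup} to the limits of $g_v/d_i$. Then \eqref{eq:average} gives $|\psi_a|\leq KAr^{-\delta}$ on $B_{1/4}$.

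(ii) Fix $\theta>0$, and consider the supremum defining $D_{V_i}(P_i;1/16)$. By Proposition~\ref{prop:nonconc}, the points with $r+t\leq\theta$ contribute $O(\theta^\kappa d_i)$. At the other points $t\leq A\theta^{-\delta}d_i$, so they lie in the graphical region $r\geq\theta/2$. There $t/d_i$ is bounded in the limit by the integral of $|\psi|$ along the segment from $z$ to $z+v$, plus the values of $|h|$ at its ends. By Lemma~\ref{lem:sup} this is at most $Kr^{-\delta}\|U\|_{1/4}$. Now let $\theta\to0$.

(iii) By (i), the vector $e_a(V_i')-e_a(V_i)\in\R^N$ has normal part $O(d_i)$ over a fixed annulus in $C\times\{0\}$. Since $b\mapsto b^\perp$ is injective, the vector itself is $O(d_i)$. The last claim is immediate.
\end{proof}

Call $U$ \emph{reduced} if each $\psi_a$ is $L^2$-orthogonal to the translation fields $b^\perp$. By Lemma~\ref{lem:expand} this does not depend on the ball used. By (iii) and \eqref{eq:axis} we can always tilt the planes to make $U$ reduced, and this does not increase $\|U\|_\rho$. We also have
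\begin{equation}\label{eq:U}
\|U\|_\rho^2=\sum c_p^2\rho^{2p},
\end{equation}
where $p$ ranges over the discrete set of numbers $\gamma_j+l-1$, with $l\geq0$ an integer. Fix $\alpha\in(0,1/2)$ so that no such $p$ satisfies $0<|p|<2\alpha$.

For an $(\epsilon,\sigma)$-admissible pair we have no information below the scale $\sigma$. We account for this by setting
\[ \hat D(\rho)=\max\{D(P;\rho),\ \sigma/\rho\}. \]

\begin{prop}\label{prop:3ann}
There are $L>1$ and $\epsilon_0\in(0,\epsilon_*)$ such that if $P$ is $(\epsilon_0,\sigma)$-admissible and $D(P;1)\leq\epsilon_0$, then the following hold.
\begin{itemize}
\item[(i)] If $\hat D(1)\geq L^\alpha\hat D(L)$, then $\hat D(L^{-1})\geq L^\alpha\hat D(1)$.
\item[(ii)] If $\hat D(1)\geq L^\alpha\hat D(L^{-1})$, then $\hat D(L)\geq L^\alpha\hat D(1)$.
\end{itemize}
\end{prop}
\begin{proof}
Fix a large $L\geq32$, and suppose that one statement fails for a sequence $P_i$ with $\epsilon_0\to0$. Let $d_i=\hat D(1)$. Then $d_i>0$, and with $\beta=\alpha$ in case (i) and $\beta=-\alpha$ in case (ii) we have
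\[ \hat D(L)\leq L^{-\beta}d_i,\qquad\hat D(L^{-1})\leq L^\beta d_i. \]
The second inequality gives $\sigma_i<d_i$, so $d_i=D(P_i;1)\to0$. Any limit of $T_i'$ is supported in $\CC$ within $B_L$, and the density bound forces it to have multiplicity one.

Apply Lemma~\ref{lem:lin} at the scales $L$ and $L^{-1}$, with planes that realize $D$ up to a factor of $2$. By part (iii), the two limits have the same reduced form $U$. Hence
\[ \|U\|_{L/4}\leq KL^{-\beta},\qquad\|U\|_{1/(4L)}\leq KL^\beta, \]
with $K$ independent of $L$. Each exponent in \eqref{eq:U} satisfies $p\geq\alpha-\beta$ or $p\leq-\alpha-\beta$. Use the first bound for the former exponents, and the second for the latter. We get $\|U\|_4\leq KL^{-\alpha}$.

Let $V_i$ be planes giving the reduced limit. By \eqref{eq:axis}, $D_{V_i}(P_i;16)=O(d_i)$. Lemma~\ref{lem:lin}(ii) now gives
\[ 1\leq\limsup d_i^{-1}D_{V_i}(P_i;1)\leq KL^{-\alpha}, \]
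which is false for large $L$.
\end{proof}

\section{The main argument}\label{sec:main}
In this section $T$ is a fixed area-minimizing current containing the origin. Let $\epsilon_1\in(0,\epsilon_0)$ be small, depending only on $\CC$. In particular we ask that $D(S;1)\leq\epsilon_0$ for every $(\epsilon_1,1)$-admissible current $S$. We say that $T$ is \emph{cylindrical on $[a,b]$} if $b^{-1}T$ is $(\epsilon_1,a/b)$-admissible.

We use the \L{}ojasiewicz--Simon inequality \cite[Theorem 3]{Simon83} in the following form. There is $\theta\in(0,1/2)$ such that any graph $\Gamma'$ over $\Gamma$ in $S^{N-1}$, with small $C^3$ norm, satisfies
\begin{equation}\label{eq:LS}
\big||\Gamma'|-|\Gamma|\big|^{1-\theta}\leq K\|H_{\Gamma'}\|_{L^2}.
\end{equation}
The first step is to show that the cross section cannot drift while $D$ is geometrically small.

\begin{prop}\label{prop:drift}
Fix $A\geq1$, and consider intervals $[a,b]$ on which $T$ is cylindrical and
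\begin{equation}\label{eq:f}
D(T;s)\leq f(s):=A\big((a/s)^\alpha+(s/b)^\alpha\big).
\end{equation}
\begin{itemize}
\item[(i)] If $[a_i,b_i]$ are such intervals, and $a_i^{-1}T$ and $b_i^{-1}T$ converge to cones, then the two cones have the same mass measure.
\item[(ii)] If $[0,b]$ is such an interval and $\CC$ is a tangent cone at $0$, then \eqref{eq:rates} holds.
\end{itemize}
\end{prop}
\begin{proof}
\noindent{\em Step 1.} We first fix an axis. We work on the interval of scales where $f\leq\epsilon_1$. Choose planes $V_s$ with $D_{V_s}(T;s)\leq2f(s)$. If $\epsilon_1$ is small, they are as close to $\R^k$ as we like.

By \eqref{eq:average}, unit vectors in $V_s$ have normal part $O(f(s))$ on $T\cap B_{s/4}\cap\{r>s/100\}$, with scale invariant bounds on derivatives. As in Lemma~\ref{lem:lin}(iii), we get $|V_s-V_{s'}|\leq Kf(s)$ for $s/2\leq s'\leq s$. Let $V=V_{\sqrt{ab}}$, or $V=\lim_{s\to0}V_s$ if $a=0$. Summing a geometric series gives $|V_s-V|\leq Kf(s)$. After a small rotation we can assume that $V=\R^k$. By \eqref{eq:axis},
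\begin{equation}\label{eq:fixed}
D_{\R^k}(T;s/2)\leq Kf(s).
\end{equation}

Near $\{y=0\}$, at radii $r$ with $f(10r)\leq\epsilon_1$, the current $T$ is the graph of a small field $u$ over $\CC$. Here $\nabla_yu=O(f(r))$, again with derivatives. When $\nabla_yu$ vanishes identically, the minimal surface system over $\CC$ reduces to that over $C$. So the slice $M=T\cap\{y=0\}$ has mean curvature $O(f(r)/r)$ in $\R^N$, with the corresponding bounds on derivatives.

\bigskip
\noindent{\em Step 2.} Let $t=-\ln r$, and view $f$ as a function of $t$. Let $\Gamma_t=r^{-1}(M\cap\partial B_r)$. It is the graph of a field $w(t)$ over $\Gamma$, small in $C^3$. Set
\[ g(t)=\|\dot w(t)\|_{L^2},\qquad\Phi(t)=r^{1-m}\int_{M\cap\partial B_r}|\nabla r|. \]
On $M$ we have $\operatorname{div}(r^{-m}x)=mr^{-m-2}|x^\perp|^2$, and $|x^\perp|/r$ is comparable to $|\dot w|$. The divergence theorem gives
\[ \Phi'\leq-2cg^2+Kfg\leq-cg^2+Kf^2. \]

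We also have $|\Phi-|\Gamma_t||\leq Kg^2$. The mean curvature of $\Gamma_t$ in the sphere is at most $K(\|\dot w\|_{C^1}+f)$, where the norm includes the $t$-derivative. Differentiating the equation for $w$ shows that $\dot w$ solves a linear elliptic system with right side $O(f)$. Interior estimates and \eqref{eq:LS} therefore give
\[ \big|\Phi(t)-|\Gamma|\big|^{1-\theta}\leq K\Big(\int_{t-1}^{t+1}g^2+f^2\Big)^{1/2}. \]

Let $t_*=-\ln\sqrt{ab}$, and note that $|\int_t^{t_*}f^2|\leq Kf(t)^2$. For a large constant $K'$ define $\Psi=\Phi-|\Gamma|+K'\int_t^{t_*}f^2$. Then $\Psi'\leq-c(g^2+f^2)$, and
\begin{equation}\label{eq:discrete}
|\Psi(t)|^{1-\theta}\leq KG(t),\qquad\text{where }G(t)^2=\Psi(t-1)-\Psi(t+1).
\end{equation}
Since $G$ is bounded and $\theta<1/2$, we have $|\Psi|^{1-\theta}\leq KG(t)$ on all of $[t-1,t+1]$. Let $\varphi=\operatorname{sgn}(\Psi)|\Psi|^\theta$. It follows that $G(t)\leq K(\varphi(t-1)-\varphi(t+1))$. Summing over unit steps, we get for $t_1<t_2$
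\begin{equation}\label{eq:length}
\|w(t_2)-w(t_1)\|_{L^2}\leq K\big(|\Psi(t_1-2)|^\theta+|\Psi(t_2+2)|^\theta\big).
\end{equation}

\bigskip
\noindent{\em Step 3.} For (i) we can assume that $b_i/a_i\to\infty$, and that the rotations in Step 1 converge. Fix a large $\Lambda$. At the scales $\Lambda a_i$ and $b_i/\Lambda$ we have $f\to A\Lambda^{-\alpha}$. By \eqref{eq:fixed}, both limit cones have $D_{\R^k}\leq K\Lambda^{-\alpha}$. Since $D$ does not depend on the scale for a cone, and $\Lambda$ is arbitrary, both are invariant under $\R^k$.

They are thus multiplicity one cylinders over cones whose links are minimal graphs over $\Gamma$. By \eqref{eq:LS} these links have area $|\Gamma|$. Therefore $\limsup|\Psi|\leq K\Lambda^{-2\alpha}$ at the two scales above. By \eqref{eq:length} the two links are within $K\Lambda^{-2\alpha\theta}$ in $L^2$, and so they are equal.

For (ii), the cone $\CC$ is invariant under $V$, so no rotation was needed in Step 1. The second estimate in \eqref{eq:rates} follows from \eqref{eq:fixed}, with $\mu=\alpha/(1+\delta)$.

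The function $\Psi$ is bounded and decreasing. By \eqref{eq:discrete} it tends to $0$, and $\Psi(t)\leq Kt^{-1/(1-2\theta)}$. Since $w\to0$ along a sequence, \eqref{eq:length} and interpolation give $|w(t)|\leq Kt^{-\mu}$ after decreasing $\mu$. Together with $\nabla_yu=O(r^\alpha)$, this proves the first estimate in \eqref{eq:rates} where $|y|\leq r/10$. A general point $z=(x,y)\in T$ has $(x,0)$ within $K|z|^{1+\mu}$ of a point of $T$. Either that point lies in the region just treated, or $|x|\leq K|z|^{1+\mu}$. The estimate follows in both cases.
\end{proof}

It remains to obtain \eqref{eq:f}. This is where hypotheses (a) and (b) enter.

\begin{prop}\label{prop:alt}
Suppose that $\rho_i^{-1}T\to\CC$, and that $T$ is cylindrical on $[a_i,b_i]$, where $a_i/\rho_i\to0$ and $b_i/\rho_i\to\infty$. We allow $a_i=0$. Assume that $C$ is non-resonant, or that $\rho_i\to0$ and (b) of Theorem~\ref{thm:main} holds. Then there are $K,\lambda>0$ such that along a subsequence one of the following holds.
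\begin{itemize}
\item[(I)] $D(T;s)\leq K(a_i/s)^\alpha$ for $a_i<s\leq\lambda\rho_i$.
\item[(II)] $D(T;s)\leq K(s/b_i)^\alpha$ for $\lambda\rho_i\leq s\leq b_i$.
\end{itemize}
\end{prop}
\begin{proof}
Let $T_i=\rho_i^{-1}T$ and $\sigma_i=a_i/\rho_i$, and let $\hat D_i(s)=\max\{D(T_i;s),\sigma_i/s\}$.

\bigskip
\noindent{\em Step 1.} Suppose that $\hat D_i(L^j)\geq L^\alpha\hat D_i(L^{j+1})$ for some fixed integer $j$ and infinitely many $i$. Proposition~\ref{prop:3ann}(i) propagates this inequality down to the scale $\sigma_i$. Since $\hat D_i$ stays bounded there, (I) follows. In the same way, if $\hat D_i(L^{j+1})\geq L^\alpha\hat D_i(L^j)$ for infinitely many $i$, then Proposition~\ref{prop:3ann}(ii) gives (II).

We can therefore assume that for each $j$ both inequalities fail once $i$ is large. Let $d_i=\hat D_i(1)$. Then $L\sigma_i\leq\hat D_i(L^{-1})<L^\alpha d_i$. Hence $\sigma_i<d_i=D(T_i;1)\to0$, and
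\[ D(T_i;L^j)\leq L^{\alpha|j|}d_i\quad\text{for large }i. \]

By Lemma~\ref{lem:lin} and \eqref{eq:axis} there are planes $V_i$ with $D_{V_i}(T_i;\rho)=O(d_i)$ for each fixed $\rho$, giving a reduced limit $U=(\psi,0)$ on all of $\CC$. It satisfies $\|U\|_{L^j/4}\leq KL^{\alpha|j|}$ for all $j$. By \eqref{eq:U} and the choice of $\alpha$, the $\psi_a$ are homogeneous of degree zero. By Lemma~\ref{lem:lin}(ii), with $\rho=16$, they are not all zero.

If $C$ is non-resonant, Lemma~\ref{lem:expand} shows that each $\psi_a$ is a translation field. As $U$ is reduced, this is a contradiction. From now on we assume (b).

\bigskip
\noindent{\em Step 2.} Rotate so that $V_i=\R^k$. For $v\in\R^k$ write $\psi_v=\sum v_a\psi_a$. The limits of the points in (b) form a basis. So for one of these sequences, say $q_i$, we have
\[ \rho_i^{-1}q_i=(x_i,y_i)\to(0,v)\quad\text{with }\psi_v\neq0. \]
Let $T_i'=T_i-(x_i,y_i)$, $P_i=(T_i,T_i')$ and $d_i'=d_i+|x_i|$. We can assume that $d_i/d_i'\to\nu$ and $x_i/d_i'\to\xi$, so $\nu+|\xi|=1$.

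By \eqref{eq:shift}, $D_{\R^k}(P_i;\rho)=O(d_i')$ for each fixed $\rho$. Apply Lemma~\ref{lem:lin} to $P_i$, normalized by $d_i'$. The displacement in the limit is
\[ h(x,y)=-\xi^\perp-\nu\int_0^1\psi_v(x,y+tv)\,dt. \]
Since $\psi_v$ is a polynomial in $y$, this is $-\xi^\perp-\nu\psi_v$ plus terms of negative degree. The degree zero part does not vanish, because $\psi_v$ is orthogonal to the translation fields. Recall that $h$ does not depend on the choice of planes. Lemma~\ref{lem:lin}(i) then gives, for each fixed $\rho$,
\[ \liminf\,D(P_i;\rho)/d_i'\geq c/\rho. \]

Let $\hat D_i'(s)=\max\{D(P_i;s),\sigma_i/s\}$. We have $\hat D_i'(1)\leq Kd_i'$ and $\alpha<1$. So along a subsequence there is a fixed $j<0$ with
\begin{equation}\label{eq:start}
\hat D_i'(L^j)>L^\alpha\hat D_i'(L^{j+1}).
\end{equation}

\bigskip
\noindent{\em Step 3.} For large $i$ the pair $P_i$ is $(\epsilon_0,\sigma_i)$-admissible. Starting from \eqref{eq:start}, apply Proposition~\ref{prop:3ann}(i) at the scales $L^j,L^{j-1},\ldots$. Stop at the first scale $s_i$ with $s_i<\sigma_i$ or $D(P_i;s_i)>\epsilon_0$. There is such a scale, since until then $\hat D_i'$ grows geometrically. We obtain
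\begin{equation}\label{eq:stop}
D(P_i;s)\leq K(s_i/s)^\alpha\quad\text{for }s_i\leq s\leq L^j.
\end{equation}
If $s_i<\sigma_i$ along a subsequence, this gives (I), since $D(T_i;s)\leq D(P_i;s)$.

Otherwise $D(P_i;s_i)>\epsilon_0$, and so $s_i\to0$. Along a subsequence $s_i^{-1}T_i$ converges to a tangent cone of $T$. The currents $s_i^{-1}T_i'$ also converge to a cone. Indeed, their density ratios at the origin, at any fixed radius, lie between $\Theta_T(q_i)$ and $\Theta_T(q_i,\rho_i)$ for large $i$, and both of these tend to $\Theta$.

For this pair of cones $D$ does not depend on the scale, and by \eqref{eq:stop} it is at most $K\Lambda^{-\alpha}$ for every $\Lambda>1$. So the two cones have the same support, which is invariant under a $k$-plane. By Hausdorff convergence of the supports, $D(P_i;s_i)\to0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:infty}]
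We have $\rho_i^{-1}T\to\CC$, with $\rho_i\to0$ or $\rho_i\to\infty$. In the second case we translate so that $0\in T$. Suppose that $\mathbf d(s^{-1}T,\CC)$ does not tend to $0$ as $s\to0$, respectively $s\to\infty$. Choose a positive $\epsilon<\epsilon_1$ smaller than its upper limit.

Let $[a_i,b_i]$ be the largest interval containing $\rho_i$ on which $\mathbf d(s^{-1}T,\CC)\leq\epsilon$. For large $i$ the endpoints are positive and finite, they tend to the same limit as $\rho_i$, and the distance equals $\epsilon$ at both. Moreover $T$ is cylindrical on $[a_i,b_i]$. Since $\CC$ is a cone, $a_i/\rho_i\to0$ and $b_i/\rho_i\to\infty$. Along a subsequence, $a_i^{-1}T$ and $b_i^{-1}T$ converge to cones at distance $\epsilon$ from $\CC$.

By Proposition~\ref{prop:alt}, the bound \eqref{eq:f} holds on $[a_i,\lambda\rho_i]$ or on $[\lambda\rho_i,b_i]$. Proposition~\ref{prop:drift}(i) then says that one of these cones has the same mass measure as $\CC$, a contradiction. So every tangent cone is $\pm\CC$. The set of tangent cones is connected, and hence $\CC$ is the only one.

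In the setting of Theorem~\ref{thm:main} we now know that $T$ is cylindrical on $[0,b]$ for some $b>0$. Apply Proposition~\ref{prop:alt} with $a_i=0$ and $b_i=b$. Either alternative gives $D(T;s)\leq Ks^\alpha$ for all small $s$, and \eqref{eq:rates} follows from Proposition~\ref{prop:drift}(ii).
\end{proof}

\section{The exceptional set, and examples}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
By Almgren's stratification, the points at which no tangent cone has $k$ translation symmetries form a set of dimension at most $k-1$, countable if $k=1$. At each other point of $Z$ the density is that of a regular cone. By \eqref{eq:LS}, area is locally constant on the separable space of closed embedded minimal submanifolds of a sphere. So there are only countably many such densities. It is therefore enough to consider the set $E\subset Z$ of points that have one given density and more than one tangent cone.

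Suppose that $\mathcal H^s(E)>0$ for some $s>k-1$. There are $p\in E$ and $\rho_i\to0$ with $\mathcal H^s_\infty(E\cap B_{\rho_i}(p))\geq c\rho_i^s$. Along a subsequence, $\rho_i^{-1}(T-p)$ converges to a cone, and the closures of $\rho_i^{-1}(E-p)\cap B_1$ converge to a compact set $E'$ with $\mathcal H^s(E')>0$. So $E'$ contains $k$ independent vectors.

By upper semicontinuity of density the cone is invariant in these directions. As $p\in Z$, it is a rotation of a cylinder $C\times\R^k$ satisfying (\dag), and hypothesis (b) holds. Theorem~\ref{thm:main} now contradicts $p\in E$. If $k=1$, the same argument with $\rho_i=|q_i-p|$ shows that $p$ is not a limit of other points $q_i\in E$. So $E$ is countable.
\end{proof}

Condition (\dag1) can be checked with the following form of Lawlor's curvature criterion~\cite{Lawlor}.

\begin{prop}\label{prop:lawlor}
Suppose that $m\geq4$, and that the shape operators of $\Gamma$ have Hilbert--Schmidt norm $|A_\nu|\leq m/8$ for all unit normals $\nu$. Suppose also that the normal exponential map of $\Gamma$ is injective on vectors of length at most $4/m$. Then (\dag1) holds with $c=1/4$.
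\end{prop}
\begin{proof}
Write points near $C$ as $s(\omega+t\nu)$, with $\omega\in\Gamma$, $\nu$ a unit normal, and $t=4\tau/m$ for $\tau\in[0,1]$. Let $\chi=(1-\tau^2)^2$, viewed as a function of $t$. Define
\[ \Omega=d\big(m^{-1}\chi s^m\big)\wedge\operatorname{vol}_\Gamma, \]
extended by zero. This form is bounded, exact, and continuous away from $0$, and it restricts to the volume form of $C$. It is simple, with norm
\[ |\Omega|=\frac{\big[(\chi-t\chi'/m)^2+(\chi'/m)^2\big]^{1/2}}{\det(1-tA_\nu)}. \]

The square of the numerator is at most $(1-\tau^2)^2(1+\tau^2)\leq1-\tau^2$. Since $A_\nu$ is trace free and $t|A_\nu|\leq\tau/2$, the determinant is at least $1-\tau^2/4$. Hence $|\Omega|\leq1-\tau^2/4$, and everywhere
\[ |\Omega|\leq1-\frac{\dist(x,C)^2}{4|x|^2}. \]
For $S$ as in (\dag1), the integrals of $\Omega$ over $S$ and $C$ in $B_R$ agree, by Stokes' theorem with a cutoff at the origin. This gives (\dag1).
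\end{proof}

\begin{remark}
Let $\Sigma^l$ be any closed, connected, oriented, embedded minimal submanifold of a sphere, and consider the minimal product
\[ \Gamma=\sqrt{\tfrac{l}{l+j}}\,\Sigma\times\sqrt{\tfrac{j}{l+j}}\,S^j,\qquad m=l+j+1. \]
Its reach is at least $c\,m^{-1/2}$ and $|A_\nu|\leq Km^{1/2}$, with constants depending only on $\Sigma$. So Proposition~\ref{prop:lawlor} applies for all large $j$. See Tang--Zhang~\cite{TZ} for earlier uses of Lawlor's criterion on minimal products.

The normal bundle of $\Gamma$ is the sum of that of $\Sigma$ and a parallel line, and the Jacobi operator preserves this splitting. The two components of a Jacobi field induced by a rigid motion are thus Jacobi fields themselves. Unless $\Sigma$ is totally geodesic, this produces fields of degrees zero and one that do not come from rigid motions. These cones are therefore resonant, and part (a) of Theorem~\ref{thm:main} does not apply to them. Part (b) and Corollary~\ref{cor:dim} apply to all of them, whatever the deformation theory of $\Sigma$.
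\end{remark}

\end{document}
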